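\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\A{\mathbb A}
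\def\PP{\mathbb P}
\def\Om{\mathcal O}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cS{\mathcal S}
\def\m{\mathfrak m}
\def\n{\mathfrak n}
\def\rb{\bar\rho}
\def\sph{\mathrm{sph}}
\def\para{\mathrm{par}}
\def\Sh{\mathrm{Sh}}

\title[Level lowering for abelian surfaces]
{On level lowering for abelian surfaces and Siegel modular forms of low weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a level-lowering theorem for Siegel modular forms of genus two
modulo $\ell$ which preserves the weight and does not require it to be
cohomological. In weight $2$ it is Mazur's principle for modular abelian
surfaces. The residual image is assumed to be large, and one eigenvalue of
Frobenius at the prime being removed is assumed to be simple; there is no
ordinarity assumption. We deduce a partial extension to dimension two of the
theorem of Serre and Mestre--Oesterl\'e on elliptic curves of prime conductor.
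The proof recovers the forms of every weight from those on a definite inner
form of $\PGSp_4$, and includes a proof of Ihara's lemma at paramodular level
for that group.
\end{abstract}

\maketitle

\section*{Introduction}

Every isogeny class of elliptic curves over $\Q$ of prime conductor $p$
contains a curve with trivial component group at $p$. This theorem of Serre
and Mestre--Oesterl\'e \cite{MO} comes from level lowering \cite{Ribet}: a
large prime dividing the order of the component group would give a cusp form
of weight $2$ and level $1$. Cremona and Pacetti \cite{CP} carried the argument
over to imaginary quadratic fields of class number one, but had to assume level
lowering as a conjecture. In their setting the form of lower level need not
lift to characteristic zero, and the usual methods do not produce it.

The same obstacle appears if one keeps the field $\Q$ and raises the
dimension, which is the case we study. Abelian surfaces correspond to Siegel
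modular forms of weight $2$. These do not contribute to the \'etale cohomology
of the Siegel threefold, and such forms modulo $\ell$ need not lift; see
\cite{CG}. Level lowering for $\GSp_4$ has been proved in cohomological weight,
by Gee and Geraghty \cite{GG} for ordinary forms, and by van Hoften \cite{vH}
and Wang \cite{Wang} at a paramodular prime under conditions on Frobenius. To
bring an abelian surface into that setting one multiplies by the Hasse
invariant, after which the weight grows with $\ell$. For Diophantine purposes
one has to return to weight $2$. The analogous return to weight one for $\GL_2$
(\cite{Gross}, \cite{Edixhoven}) uses ordinary companion forms and the fact
that an eigenform is determined by its eigenvalues. An abelian surface need not
be ordinary, and no such multiplicity one statement is available for Siegel
forms modulo $\ell$.

Our main results are Theorem~\ref{thm:main} and
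Corollaries~\ref{coro:surfaces} and~\ref{coro:prime}. The theorem says that an
eigenform modulo $\ell$ of paramodular level at $p$, in any weight, is old at
$p$ if its Galois representation has large image, is unramified at $p$, and has
a certain eigenvalue of Frobenius with multiplicity one. The last condition
corresponds to the condition $p\not\equiv1\pmod\ell$ in Mazur's principle. For
a modular abelian surface of odd prime conductor $p$, it follows that a prime
$\ell\ge7$ can divide the order of the component group only if it divides
$p(p-1)(p+1-ab)$, where $a$ and $b$ are the traces of Frobenius attached to the
toric and abelian parts of the reduction. This falls short of a full analogue
of the theorem of Mestre and Oesterl\'e. We cannot treat those remaining
primes, so we do not obtain a uniform bound on the component group. Nor do we
address the conjecture of \cite{CP} itself.

The proof has three steps. First, we show that the space of forms of a given
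weight is the value of a left exact functor on the space of automorphic forms
on a definite group. This refines the correspondence of Hecke eigenvalues due
to Serre \cite{Serre} and Ghitza \cite{Ghitza}. It reduces the theorem to the
exactness of a short complex in which the weight no longer appears.

Second, we prove Ihara's lemma for the definite group. For unitary groups such
a lemma was conjectured in \cite{CHT}, and was proved for banal primes, under
further conditions, by Yang \cite{Yang}. Our method is different. A form in the
kernel of the degeneracy map restricts to a form on a product of two quaternion
groups on which the two Hecke operators at $p$ agree; this is the relation by
which Heim \cite{Heim} characterised the Maass space. We show that the relation
would persist in a Taylor--Wiles family, where it is impossible for reasons of
dimension. The construction of the family is related to the norm relations of
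\cite{Loeffler} and \cite{KN}, and the Taylor--Wiles method was applied to
Ihara's lemma in another way in \cite{MS}.

Third, after Ihara's lemma the failure of exactness is a sum of local
invariants over automorphic representations. We prove that the corresponding
sum vanishes for the cohomology of the paramodular threefold, using the
Picard--Lefschetz formula as in \cite{vH} and \cite{Wang}. The sum is linear in
the test function at $\ell$, so its vanishing passes to the definite group.

Section~\ref{sec:background} fixes the definitions and states the results on
automorphic forms that we use. Among them is Arthur's endoscopic
classification, which we take as given, as is done in \cite{BCGP1}.
Section~\ref{sec:main} contains the main theorem and its applications. The
first two steps occupy Sections~\ref{sec:ss} and~\ref{sec:Ihara}, and the third
occupies Sections~\ref{sec:etale} and~\ref{sec:definite}.

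\subsection*{Notation and terminology}
The letters $p$ and $\ell$ denote distinct primes, with $\ell\ge11$ except in
Corollary~\ref{coro:prime}. We put $k=\overline\F_\ell$. We let $E$ be a finite
extension of $\Q_\ell$, enlarged when necessary, with ring of integers $\Om$,
uniformiser $\varpi$, residue field $\F$ and normalised valuation $v$. The
cyclotomic character is $\chi$, and $\Frob_r$ is an arithmetic Frobenius at $r$.

Let $G=\PGSp_4$, let $K=G(\Z_p)$, and let $K(p)$ be the image in $G(\Q_p)$ of
the paramodular group. For a prime $q$, let $D_q$ be the quaternion algebra
ramified at $q$ and $\infty$, let $\tilde J_q=\GU_2(D_q)$, and let $J_q$ be its
adjoint group. We identify $J_q(\Q_r)$ with $G(\Q_r)$ for $r\ne q$. A compact
open subgroup $\prod U_r$ is \emph{small} if $U_r$ is torsion-free for some
$r\nmid\ell p$.

\section{Siegel modular forms and modularity of abelian surfaces}\label{sec:background}

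For neat $U\subset\GSp_4(\A^{\infty,\ell})$ let $X_U$ be the Siegel threefold
over $k$, and let $\omega$ be its Hodge bundle. A \emph{weight} is a pair
$\kappa=(k_1,k_2)$ with $k_1\ge k_2$ and $k_1+k_2$ even; weight $2$ means
$(2,2)$. Put $\omega^\kappa=\Sym^{k_1-k_2}\omega\otimes(\det\omega)^{k_2}$. The
group $\GSp_4(\A^{\infty,\ell})$ acts on $\varinjlim H^0(X_U,\omega^\kappa)$.
We twist this action by the integral power of $|\nu|$ which in characteristic
zero makes the central characters unitary, $\nu$ being the similitude. The
vectors fixed by the centre form a representation $M_\kappa$ of
$G(\A^{\infty,\ell})$.

Let $T_r$ and $R_r$ be the spherical Hecke operators given by
$\diag(r,r,1,1)$ and $\diag(r^2,r,r,1)$, and put
\[
 P_r(x)=x^4-r^{-1}T_rx^3+r^{-1}(R_r+r^2+1)x^2-T_rx+r^2 .
\]
Its roots are $r^{1/2}$ times the Satake parameters. We call a representation
\[
 \rb:\Gal(\overline\Q/\Q)\longrightarrow\GSp_4(\F'),\qquad \F'\subset k
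 \text{ finite},
\]
\emph{large} if it has multiplier $\chi$ and its image contains $\Sp_4(\F')$.
Fix such a $\rb$. Let $S$ be a finite set of primes containing $\ell$ and $p$,
outside which $\rb$ is unramified and our levels are hyperspecial. Let $\m$ be
the maximal ideal of $\Om[T_r,R_r:r\notin S]$ modulo which $P_r$ is the
characteristic polynomial of $\rb(\Frob_r)$.

Fix a sign $a=\pm1$. For a smooth representation $V$ of $G(\Q_p)$ put
$V^\sph=V^K$, and let $V^\para$ be the subspace of $V^{K(p)}$ on which the
Atkin--Lehner involution $w$ acts by $-a$. Define
\[
 \theta=(1-aw)\Tr_{K(p)/K\cap K(p)}:V^\sph\to V^\para,\qquad
 \tau=\Tr_{K/K\cap K(p)}:V^\para\to V^\sph .
\]
The set $G(\Q_p)/K$ consists of the homothety classes of lattices
$L\subset\Q_p^4$ which are self-dual for a multiple of the symplectic form.
The set $G(\Q_p)/K(p)$ consists of the classes of their sublattices $\Lambda$
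of index $p$, and $w$ sends $\Lambda$ to $\Lambda^\vee$. In these terms
\begin{equation}\label{eq:theta}
 (\theta\phi)(\Lambda)=\sum_{\Lambda\subsetneq L\subsetneq\Lambda^\vee}\phi(L)
 -a\sum_{p\Lambda^\vee\subsetneq L\subsetneq\Lambda}\phi(L).
\end{equation}
Summing over the sublattices of index $p$ in a given $L$ gives
\begin{equation}\label{eq:tautheta}
 \tau\theta=p^3+p^2+p+1+R_p-a(p+1)T_p=pP_p(a).
\end{equation}

We take the following from the tables in \cite[Appendix A]{RS}. If $\pi$ is
irreducible and tempered and $\pi^\para\ne0$, then $\pi^\para$ is a line, and
$\pi$ is either unramified or of type IIa. In the second case the parameter has
monodromy of rank one, and Frobenius has characteristic polynomial
\begin{equation}\label{eq:IIa}
 (x-a)(x-ap)(x^2-bx+p).
\end{equation}
The operator $T=[K(p)\diag(p,p,1,1)K(p)]$ then acts on $\pi^\para$ by
$pb+a(p+1)$. We call the two cases \emph{old} and \emph{new}.

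Let $\mathcal P$ be the set of cuspidal representations $\Pi$ of $\GL_4/\Q$ of
symplectic type, cohomological for trivial coefficients and unramified outside
$S$, whose Galois representation $\rho_\Pi$ lifts $\rb$. Here $\rho_\Pi$ is
normalised to have multiplier $\chi$. Each $\Pi_r$ is tempered, and for
$r\ne\ell$ it corresponds to $\rho_\Pi$, monodromy included \cite{Caraiani}.
Write $\pi_r(\Pi)$ for the direct sum of the $L$-packet of $G(\Q_r)$ attached
to $\Pi_r$. Write $\pi'_r(\Pi)$ for the corresponding sum, possibly zero, for
$J_r(\Q_r)$. Let $\Sh_U$ be the Shimura variety of $G$ over $\overline\Q$.

\begin{thm}\label{thm:Arthur}
Let $U$ denote a small compact open subgroup of the relevant group.
\begin{enumerate}
\item $H^3(\Sh_U,\overline E(2))_\m=\bigoplus_{\Pi\in\mathcal P}
 \rho_\Pi\otimes\bigl(\bigotimes_r\pi_r(\Pi)\bigr)^U$.
\item For $q\in\{\ell,p\}$, the localisation at $\m$ of the space of
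 $\overline E$-valued functions on $J_q(\Q)\backslash J_q(\A^\infty)/U$ is
 $\bigoplus_{\Pi\in\mathcal P}
 \bigl(\pi'_q(\Pi)\otimes\bigotimes_{r\ne q}\pi_r(\Pi)\bigr)^U$.
\item Every test function $h'$ on $J_\ell(\Q_\ell)$ has a transfer $h$ to
 $G(\Q_\ell)$, in the sense of stable orbital integrals. For any transfer,
 $\tr\pi'_\ell(\Pi)(h')=\pm\tr\pi_\ell(\Pi)(h)$, with a sign independent of
 $\Pi$.
\end{enumerate}
\end{thm}
\begin{proof}
As $\rb$ is absolutely irreducible, only parameters of general type contribute,
and every member of such a packet has multiplicity one. See \cite{Arthur},
\cite{GT} and \cite{Weissauer} for (1), \cite{Ishimoto} and \cite{RW} for (2),
and \cite{ChanGan} for (3).
\end{proof}

\begin{thm}\label{thm:vanishing}
For small $U$ we have $H^i_c(\Sh_U,\F)_\m=H^i(\Sh_U,\F)_\m$, and these groups
vanish for $i\ne3$.
\end{thm}
\begin{proof}
The eigenvalues in the boundary cohomology come from proper Levi subgroups, so
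their Galois representations are reducible. This gives the equality. The image
of $\rb$ contains $\GSp_4(\F_\ell)$, and hence a generator of the cyclic torus
of order $(\ell^2+1)(\ell-1)$. Its similitude generates $\F_\ell^\times$, and
no ratio of two of its four eigenvalues lies in $\F_\ell$. So $\m$ is generic
at any prime with this Frobenius. For generic $\m$, the groups $H^i$ vanish for
$i<3$ and the groups $H^i_c$ vanish for $i>3$ (\cite{HL}, \cite{YZ}).
\end{proof}

An abelian surface $A/\Q$ of conductor $N$ is \emph{modular} if $L(A,s)$ is the
spin $L$-function, bad factors included, of a cuspidal paramodular newform of
weight $2$ and level $N$. This is conjectured whenever
$\mathrm{End}_\Q(A)=\Z$ \cite{BK}; for known cases see \cite{BPPTVY} and
\cite{BCGP2}. We shall also need the following.

\begin{thm}\label{thm:levelone}
There is no non-zero form of weight $2$ and level $1$ over $k$.
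\end{thm}
\begin{proof}
By \cite{Ichikawa}, the ring of scalar-valued forms of level $1$ over $k$ is
generated in weights $4$, $6$, $10$, $12$ and $35$.
\end{proof}

\section{Level lowering and abelian surfaces of prime conductor}
\label{sec:main}

Let $\cA$ be the space of locally constant functions
$J_\ell(\Q)\backslash J_\ell(\A^\infty)\to k$.

\begin{thm}\label{thm:main}
Let $\ell\ge11$, and let $\rb$ be large and unramified at $p\ne\ell$. Suppose
that $a=\pm1$ is not a multiple root of the characteristic polynomial of
$\rb(\Frob_p)$. Then for every weight $\kappa$ and every compact open
$U\subset G(\A^{\infty,\ell p})$, the map
\[
 \theta:M_\kappa^{U,\sph}[\m]\longrightarrow M_\kappa^{U,\para}[\m]
\]
is bijective. In particular, if $\rb$ arises from a form of level $UK(p)$ with
Atkin--Lehner sign $-a$, then it arises from a form of the same weight and of
level $UK$.
\end{thm}
\begin{proof}
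Suppose first that $U$ is small. By Theorem~\ref{thm:definite} below, the map
$\theta:\cA^{U,\sph}[\m]\to\cA^{U,\para}[\m]$ is an isomorphism of
representations of $J_\ell(\Q_\ell)$. By Theorem~\ref{thm:functor}, we have
$M_\kappa=\Hom_{\tilde J_\ell(\Q_\ell)}(\cD_\kappa,\cA)$ for a certain
representation $\cD_\kappa$. The functor $\Hom(\cD_\kappa,-)$ commutes with
taking invariants and eigenspaces, so the result follows.

In general, choose a small normal open subgroup $U'\subset U$, enlarge $S$, and
let $\m'$ be the resulting ideal. A form $f\in M_\kappa^{U,\para}[\m]$ equals
$\theta g$ for a unique $g\in M_\kappa^{U',\sph}[\m']$. By uniqueness $g$ is
fixed by $U$, and then killed by $\m$.
\end{proof}

Let $A/\Q$ be an abelian surface, and let $p$ exactly divide its conductor. The
identity component of the reduction is an extension of an elliptic curve by a
one-dimensional torus. Let $b_p$ be the trace of Frobenius of the elliptic
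curve. Put $a_p=1$ if the torus is split and $a_p=-1$ otherwise, and let
$\Phi_p$ be the geometric component group.

\begin{coro}\label{coro:surfaces}
Let $A/\Q$ be a modular abelian surface of conductor $N$. Let $\ell\ge11$ be a
prime not dividing $N$ such that the Galois image on $A[\ell]$ is
$\GSp_4(\F_\ell)$. Let $d$ be a product of distinct primes $p\,\|\,N$
satisfying
\[
 \ell\mid\#\Phi_p,\qquad \ell\nmid(p-1)(p+1-a_pb_p).
\]
Then $A[\ell]$ arises from a form over $k$ of weight $2$ and paramodular level
$N/d$. If $\ell$ exceeds a bound depending only on $N/d$, it arises from a cusp
form of that weight and level in characteristic zero.
\end{coro}
\begin{proof}
Scale the newform of $A$ so that it has non-zero reduction. At a prime
$p\mid d$, its Euler factor shows that its Atkin--Lehner sign is $-a_p$
(\cite[\S7.5]{RS}). The module $A[\ell]$ is unramified at $p$ because $\ell$
divides $\#\Phi_p$. Frobenius has the polynomial \eqref{eq:IIa} with $a=a_p$
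and $b=b_p$, and $a_p$ is a simple root modulo $\ell$ by hypothesis. Apply
Theorem~\ref{thm:main} at each $p\mid d$ in turn. The signs at the other primes
are preserved, since $\theta$ is injective.

Now fix $N/d$, and take a toroidal compactification of a neat Galois cover.
Its $H^1(\omega^\kappa)$ is finitely generated over a ring $\Z[1/n]$. For large
$\ell$ this module has no $\ell$-torsion and the degree of the cover is prime to
$\ell$, so every form over $k$ lifts. The eigenvalues lift by the
Deligne--Serre lemma, and the lift is cuspidal because $A[\ell]$ is absolutely
irreducible.
\end{proof}

For prime conductor the hypothesis on the image can be dropped.

\begin{coro}\label{coro:prime}
Let $A/\Q$ be a modular abelian surface of odd prime conductor $p$. Every prime
$\ell\ge7$ dividing $\#\Phi_p$ divides $p(p-1)(p+1-a_pb_p)$.
\end{coro}
\begin{proof}
Suppose that $\ell\ne p$ divides $\#\Phi_p$. Then $A[\ell]$ extends to a finite
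flat group scheme over $\Z$. If $\ell\le17$, it is isomorphic to
$(\Z/\ell)^2\oplus\mu_\ell^2$ by \cite[Th\'eor\`eme B]{Fontaine}. This gives
$\ell^2\le\#A(\F_2)\le(1+\sqrt2)^4<49$, which is false. So $\ell\ge19$. By
Corollary~\ref{coro:surfaces} and Theorem~\ref{thm:levelone}, it suffices to
show that the image is $\GSp_4(\F_\ell)$.

Suppose that $V=A[\ell]\otimes k$ is reducible. Its constituents then have
dimension at most two. A constituent of dimension two has determinant $1$,
$\chi$ or $\chi^2$. In the first and last cases it or its Cartier dual is
everywhere unramified, which is impossible. The middle case is excluded by
Serre's conjecture in level $1$ and weight $2$ \cite{Khare}. So the
constituents are $1,1,\chi,\chi$, and the trace of $\Frob_2$ is congruent to
$6$ modulo $\ell$. This contradicts the Weil bound $4\sqrt2$.

Thus $V$ is irreducible. By \cite{Raynaud} and self-duality, tame inertia at
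$\ell$ acts through one of the following, where $\psi_n$ is a fundamental
character of level $n$:
\[
 \{1,1,\chi,\chi\},\quad\{1,\chi,\psi_2,\psi_2^\ell\},\quad
 \{\psi_2,\psi_2,\psi_2^\ell,\psi_2^\ell\},\quad
 \{\psi_4^{\ell^i(1+\ell)}\}_{0\le i\le3}.
\]
In each case the projective order is at least $\ell-1$, and the characters do
not form a geometric progression. As in \cite{Dieulefait}, this excludes the
exceptional and symmetric cube cases in the classification of subgroups of
$\GSp_4(\F_\ell)$. Hence, if the image is proper, $V$ is induced from a
quadratic field. That field is unramified outside $\ell$, so it is ramified at
$\ell$. Two of the characters above would then have a ratio of order $2$, and
none do.
\end{proof}

\section{Modular forms along the supersingular locus}
\label{sec:ss}

Write $\widehat X_U$ for the formal completion of $X_U$ along its supersingular
locus, which is a projective curve.

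\begin{lemma}\label{lemma:Lefschetz}
The restriction map
$H^0(X_U,\omega^\kappa)\to H^0(\widehat X_U,\omega^\kappa)$ is bijective.
\end{lemma}
\begin{proof}
This is an instance of Grothendieck's Lefschetz property. Let $j:X_U\to X^*$ be
the minimal compactification. It is normal and its boundary has codimension
two, so $j_*\omega^\kappa$ is coherent and reflexive. The line bundle
$\det\omega$ is ample on $X^*$.

On the zero locus of the Hasse invariant in $X^*$ there is a second Hasse
invariant, whose zero set is exactly the supersingular locus \cite{Boxer}. A
power of it extends to $X^*$. Choose two further sections with no common zero
on the supersingular locus, and raise all four to powers of equal weight. We
obtain a finite map $\pi:X^*\to\PP^3$ under which the supersingular locus is,
as a set, the preimage of a line.

The sheaf $\pi_*j_*\omega^\kappa$ is reflexive, so it is the kernel of a map
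between direct sums of line bundles. Completion is exact and $H^0$ is left
exact. It therefore suffices to treat $\mathcal O(n)$ on $\PP^3$, completed
along a line. Restriction is injective. Filtering by powers of the ideal of the
line bounds the dimension of the space of formal sections by
$\sum_{i=0}^n(i+1)(n-i+1)$, which is $h^0(\PP^3,\mathcal O(n))$.
\end{proof}

\begin{thm}\label{thm:functor}
For each weight $\kappa$ there are a smooth $k$-representation $\cD_\kappa$ of
$\tilde J_\ell(\Q_\ell)$ and a $G(\A^{\infty,\ell})$-equivariant isomorphism
\[
 M_\kappa\cong\Hom_{\tilde J_\ell(\Q_\ell)}(\cD_\kappa,\cA),
\]
where on the right we take the $G(\A^{\infty,\ell})$-smooth vectors.
\end{thm}
\begin{proof}
Let $\mathcal M$ be the supersingular Rapoport--Zink formal scheme over $k$. By
\cite[Theorem 6.30]{RZ},
\[
 \widehat X_U=\tilde J_\ell(\Q)\backslash
 \bigl(\mathcal M\times\GSp_4(\A^{\infty,\ell})/U\bigr),
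\]
compatibly with Hecke operators and with the universal $\ell$-divisible groups.

The formal scheme $\mathcal M$ is the union of its proper closed subschemes
$Z$, meaning those which are proper over $k$. Put
$\cD=\varinjlim_Z H^0(Z,\omega^\kappa)^*$, so that
$\cD^*=H^0(\mathcal M,\omega^\kappa)$. By rigidity of quasi-isogenies, every
element of $\tilde J_\ell(\Q_\ell)$ close enough to $1$ lifts to an
automorphism of the $\ell$-divisible group over $Z$ which is congruent to $1$
modulo $\ell$. Such an element acts trivially on $Z$ and on $\omega|_Z$. Hence
$\cD$ is smooth.

By Lemma~\ref{lemma:Lefschetz}, an element of $H^0(X_U,\omega^\kappa)$ is a
$\tilde J_\ell(\Q)$-equivariant map $f:\GSp_4(\A^{\infty,\ell})/U\to\cD^*$. For
$\delta\in\cD$, the function $g\mapsto\langle f(g^\ell),g_\ell\delta\rangle$ on
$\tilde J_\ell(\Q)\backslash\tilde J_\ell(\A^\infty)/U$ is locally constant.
This identifies the forms $f$ with the $\tilde J_\ell(\Q_\ell)$-equivariant
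maps from $\cD$ to the space of such functions. The inverse is evaluation at
$g_\ell=1$.

The reduction of $|\nu|$ extends to a locally constant character of
$\tilde J_\ell(\Q)\backslash\tilde J_\ell(\A^\infty)$. Our normalisation of the
Hecke action therefore only replaces $\cD$ by a twist $\cD_\kappa$. Finally, by
weak approximation, a locally constant function fixed by the centre away from
$\ell$ is fixed by the whole centre.
\end{proof}

\section{Ihara's lemma for the definite group}
\label{sec:Ihara}

In this section there is no hypothesis on $\rb$ at $p$.

\begin{thm}\label{thm:Ihara}
If $\rb$ is large, then $\theta:\cA^{U,\sph}_\m\to\cA^{U,\para}_\m$ is
injective for every compact open $U\subset J_\ell(\A^{\infty,p})$.
\end{thm}

Put $D=D_\ell$, and let $H=D^1\times D^1\subset\tilde J_\ell$ be the diagonal
product of the norm one groups. For $r\ne\ell$, the group $H(\Q_r)$ is
$\SL(V_1)\times\SL(V_2)$, where $\Q_r^4=V_1\oplus V_2$ is an orthogonal
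decomposition compatible with the standard lattice.

\subsection{Local preliminaries}
Call a prime $r\notin S$ \emph{regular} if $r\equiv1\pmod\ell$ and
$\rb(\Frob_r)$ has four distinct eigenvalues. Fix such an $r$.

We recall some facts about a split group over $\Q_r$; see \cite{Vigneras}. Let
$I$ be an Iwahori subgroup and $\mathsf{TN}$ a Borel subgroup. Let $I^+$ and
$\mathsf T^+$ be the maximal pro-$r$ subgroups of $I$ and $\mathsf T$. For
every smooth $k$-representation $V$ we have
\begin{equation}\label{eq:Jacquet}
 V^{I^+}\cong(V_{\mathsf N})^{\mathsf T^+}.
\end{equation}
Indeed, the right side is the localisation of the left at the Hecke operator of
a strictly dominant element, and that operator is invertible. Thus $\mathsf T$
acts on $V^{I^+}$ through Hecke operators. As $r=1$ in $k$, the Iwahori--Hecke
algebra is the group algebra of $X_*(\mathsf T)\rtimes W$, and all modulus
characters are trivial.

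\begin{lemma}\label{lemma:ps}
Let $\phi\in\cA$ be fixed by $G(\Z_r)$, and suppose that it is an eigenvector
for $T_r$ and $R_r$ with the eigenvalues given by $\m$. The representation $V$
of $G(\Q_r)$ generated by $\phi$ is a direct sum of irreducible unramified
principal series with this Satake parameter.
\end{lemma}
\begin{proof}
The eight characters $\eta$ of $X_*(\mathsf T)$ lying over the Satake parameter
are distinct. Hence the $I^+$-invariants of the principal series $I(\eta)$ form
a simple Hecke module. Every non-zero subrepresentation of $I(\eta)$ has
$I^+$-invariants, by Frobenius reciprocity and \eqref{eq:Jacquet}. By duality,
so does every non-zero quotient. Therefore $I(\eta)$ is irreducible.

Since the $\eta$ are distinct, $\phi$ is a sum of eigenvectors
$\phi_\eta\in V^I$ for $\mathsf T$. The representation $V$ is admissible. By
\eqref{eq:Jacquet} and second adjointness, each $\phi_\eta$ lies in the image
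of a map to $V$ from one of these principal series.
\end{proof}

Let $I_1(r)$ be the subgroup of the Iwahori subgroup of $\SL_2(\Z_r)$ whose
diagonal entries have order prime to $\ell$ modulo $r$. Let $\Delta_r$ be the
quotient, a cyclic $\ell$-group. Let $z_1$ and $z_2$ be the operators given,
through \eqref{eq:Jacquet} for $H$, by $\diag(r,r^{-1})$ in the two factors.
Put
\[
 e_r=\prod_\alpha(z_1z_2-\alpha^2)(z_1z_2^{-1}-\alpha^2),
\]
where $\alpha$ runs over the eigenvalues of $\rb(\Frob_r)$.

\begin{lemma}\label{lemma:trace}
With $\phi$ and $V$ as above, there are an integer $n\ge0$ and a vector
$\phi'\in V$, fixed by $I_1(r)\times\SL_2(\Z_r)$, such that
$\Tr_{\Delta_r}\phi'=e_r^n\phi$.
\end{lemma}
\begin{proof}
We may assume that $V$ is a principal series. It is then the space of sections
of a line bundle on the variety of flags, a flag being a line inside a
Lagrangian plane. Let $B_H=\mathsf T_H\mathsf N_H$ be the Borel subgroup of
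$H(\Q_r)$. It has finitely many orbits on the flags, which we now examine. Let
$\mu_\pm$ be the cocharacters $t\mapsto(t,t^{\pm1})$ of $\mathsf T_H$.

Suppose that the plane is the graph of an isomorphism $V_1\to V_2$. The line of
the flag and the two lines fixed by $B_H$ then give three lines in $V_1$. If
they are distinct, the orbit is open and the stabiliser is $\{\pm1\}$. If not,
a split torus of $\SL(V_1)$ preserves all three, so the stabiliser contains a
$B_H$-conjugate of the image of $\mu_+$ or $\mu_-$.

Otherwise the plane is a sum of lines $l_1\subset V_1$ and $l_2\subset V_2$. In
the two factors of $B_H$ choose split tori preserving $l_1$ and $l_2$, and
couple them so that they act on these lines by the same character. Again the
stabiliser contains a conjugate of the image of $\mu_+$ or $\mu_-$.

Filter $V_{\mathsf N_H}$ by orbits. The open orbits give a subrepresentation
which is a sum of representations compactly induced from $\{\pm1\}$ to
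$\mathsf T_H$. Its $\mathsf T_H^+$-invariants $V_0$ are thus projective over
$k[\mathsf T_H(\F_r)]$. On the piece from any other orbit, one of the elements
$\mu_\pm(r)$ acts by the value of the inducing character on a Weyl conjugate of
$\mu_\pm(r)$. In $G$ the cocharacter $\mu_\pm$ is twice a minuscule one, so this
value is one of the $\alpha^2$.

It follows that $e_r^n\phi\in V_0$ for some $n$. This vector is fixed by
$\mathsf T_H(\F_r)$, so by projectivity it is the trace under that group of some
$\phi_0\in V_0$. It is also fixed by the second $\SL_2(\Z_r)$, because $e_r$ is
symmetric in $z_2$ and $z_2^{-1}$. We may therefore take for $\phi'$ the trace
of $\phi_0$ to $I_1(r)\times\SL_2(\Z_r)$, divided by $r+1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Ihara}}
Suppose that $\phi\ne0$ is killed by $\m$ and by $\theta$.

\smallskip
\noindent{\bf Choice of a function.}
Choose a regular prime $r_0$. By Lemma~\ref{lemma:ps}, the representation
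generated by $\phi$ at $r_0$ contains the space of functions on the flags over
$\F_{r_0}$. The first factor $\SL_2(\F_{r_0})$ acts freely on the flags whose
plane is a graph. So we may replace $\phi$ by a non-zero vector which is
isotypic under this factor for a cuspidal representation of dimension $r_0-1$.
That representation is projective, since $\ell\nmid r_0+1$.

By weak approximation, $\phi(g)\ne0$ for some
$g\in J_\ell(\A^{\infty,pr_0})$. We translate by $g$ and enlarge $S$. Then
$\phi|_H\ne0$, and $\phi$ is still killed by $\theta$ and by $\m$.

Let $\cS(W)$ denote the space of $\F$-valued functions on
$D^\times\backslash(D\otimes\A^\infty)^\times/W$. The corresponding double
quotient for $D^1$ is a fibre of the reduced norm on this one. Extension by zero
thus turns $\phi|_H$ into an element $\psi\in\cS(W)\otimes\cS(W)$, compatibly
with the Hecke operators of $\SL_2$ used below. We take $W$ sufficiently small,
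maximal at $p$ and outside $S$, and of principal level $r_0$ at $r_0$. We let it
contain the pro-$\ell$ part of $\widehat\Z^\times$, so that the centre acts
semisimply.

Choose maximal ideals $\n_1,\n_2$ of the Hecke algebra at which $\psi$ has a
non-zero component, and let $\rb_1,\rb_2$ be their two-dimensional Galois
representations. By projectivity, $\n_1$ comes from a form in characteristic
zero which is supercuspidal of depth zero at $r_0$. The ratio of its two
inertial characters is non-trivial of order dividing $r_0+1$, so it remains
non-trivial modulo $\ell$. Hence $\rb_1$ is absolutely irreducible on a
decomposition group at $r_0$. Since $r_0\equiv1\pmod\ell$, it is absolutely
irreducible over $\Q(\zeta_\ell)$.

\smallskip
\noindent{\bf The relation at $p$.}
Let $A_1$ and $A_2$ be the adjacency operators on the trees of $\SL(V_1)$ and
$\SL(V_2)$ at $p$. Evaluating $\phi$ on the lattices $L_1\oplus L_2$ gives a
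function $\Psi$ on pairs of vertices of equal parity. Apply \eqref{eq:theta} to
$\Lambda=\Lambda_1\oplus L_2$, with $\Lambda_1$ of index $p$ in $L_1$. The first
sum runs over the neighbours of $\Lambda_1$ and the second over those of $L_2$.
So $A_1\Psi=aA_2\Psi$, whence $A_1^2\Psi=A_2^2\Psi$.

Write $t$ for the operator $A_1^2$ on $\cS(W)$; it is the square of the usual
Hecke operator at $p$, divided by the central one. We have shown that
$t\otimes1-1\otimes t$ kills the restriction to $H$ of every function killed by
$\theta$. Let $P$ be the characteristic polynomial of $t$ on $\cS(W)_{\n_2}$.

\smallskip
\noindent{\bf Taylor--Wiles primes.}
We recall what the Taylor--Wiles--Kisin construction gives for $\rb_1$
(\cite[\S3]{Kisin1}, \cite{Kisin2}, \cite[\S5]{Gee}). There are integers $s,j$
and a complete noetherian local ring $R_\infty$, flat over $\Om$ and of
dimension $1+s+j$. It is a power series ring over a completed tensor product of
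local lifting rings with fixed determinant. At $p$ we take the ring of
unramified lifts. At $\ell$ we take the ring of potentially semistable lifts of
weight $2$ with one of the finitely many types allowed by $W$.

For each $m$ there is a set $Q$ of $s$ primes $r\equiv1\pmod{\ell^m}$, at which
$\rb_1(\Frob_r)$ has distinct eigenvalues, with the following properties. Put
$\Delta=\prod_{r\in Q}\Delta_r$. Let $\cS_Q$ be the space of forms with the
usual auxiliary level at $Q$, which meets $\SL_2(\Z_r)$ in $I_1(r)$, localised
at $\n_1$ and at one eigenvalue of Frobenius for each $r\in Q$. Then $\cS_Q$ is
free over $\F[\Delta]$, and projection identifies $\cS(W)_{\n_1}$ with
$\cS_Q^\Delta$. The ring $R_\infty$ acts on
\[
 N=\cS_Q^*[[x_1,\dots,x_j]]
\]
through a ring containing the image of
$\Omega=\F[\Delta][[x_1,\dots,x_j]]$, and $t$ acts as
$p\,(\tr\Frob_p)^2/\det\Frob_p$.

The primes in $Q$ are subject only to Chebotarev conditions in a finite Galois
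extension of $\Q$. We may assume that this extension also splits $\rb_2$. The
non-abelian composition factors of its Galois group are of the form
$\PSL_2(\F_{\ell^i})$ or $A_5$. So $\rb$ still has image containing
$\Sp_4(\F')$ over this extension, and we may in addition prescribe the class of
$\rb(\Frob_r)$ in $\Sp_4(\F')$.

Let $\lambda_i$ be the ratio of the eigenvalues of $\rb_i(\Frob_r)$. We choose
$\rb(\Frob_r)$ in $\SL_2(\F_\ell)\times\SL_2(\F_\ell)$ with distinct
eigenvalues, none of whose squares equals $\lambda_1^{\pm1}\lambda_2^{\pm1}$.
This asks for two different traces outside a set of at most six elements, which
is possible as $\ell\ge11$. Each $r\in Q$ is now regular, and $e_r$ acts
invertibly on $\cS_Q\otimes\cS(W)_{\n_2}$.

Apply Lemma~\ref{lemma:trace} successively at the primes of $Q$. The resulting
function is still killed by $\theta$. Restrict it to $H$ and project to
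$\cS_Q\otimes\cS(W)_{\n_2}$. We obtain a vector killed by
$t\otimes1-1\otimes t$, and hence by $P(t)\otimes1$. Its trace under $\Delta$
is the image of the projection of $\psi$ under an invertible operator, so it is
not zero. Some coordinate of this vector is therefore an element of
$\cS_Q[P(t)]$ with non-zero trace. Such an element generates a free
$\F[\Delta]$-module. Dually, $N/P(t)N$ surjects onto $\Omega$ as an
$\Omega$-module.

\smallskip
\noindent{\bf The contradiction.}
Let $\mathfrak a$ be the maximal ideal of $\Omega$. For $n\le\ell^m$, the
surjection shows that
\[
 \operatorname{length}N/(P(t),\mathfrak a^n)N\ge\binom{n+s+j-1}{s+j}.
\]
Put $c=\dim\cS(W)_{\n_1}=\dim N/\mathfrak aN$, and let $\m_\infty$ be the
maximal ideal of $R_\infty$. The module $N$ has $c$ generators over $R_\infty$,
and $\m_\infty^cN\subset\mathfrak aN$. So the same length is at most $c$ times
that of $R_\infty/(\varpi,P(t),\m_\infty^{cn})$.

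Modulo $\varpi$, the unramified lifting ring at $p$ is a power series ring in
which $t$ is not constant. Hence $P(t)$ is not a zero divisor in
$R_\infty/\varpi$, and $R_\infty/(\varpi,P(t))$ has dimension at most $s+j-1$.
The upper bound is thus $O(n^{s+j-1})$, independently of $m$. Taking $n$ and
then $m$ large gives a contradiction. \qed

\section{The paramodular threefold in characteristic $p$}
\label{sec:etale}

In this section $\rb$ is unramified at $p$, and $a$ is a simple eigenvalue of
$\rb(\Frob_p)$. Since $\rb$ is symplectic, $ap$ is then another simple
eigenvalue.

\subsection{The level-lowering complex}
Let $R$ be the universal deformation ring of $\rb$, as a representation into
$\GL_4$ unramified outside $S$. It acts through Hecke operators on the integral
versions of the spaces in Theorem~\ref{thm:Arthur}, by \cite{Carayol}. Choose a
lift $\varphi$ of $\Frob_p$, and an element $\sigma$ of inertia at $p$ which
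generates its $\Z_\ell$-quotient. By Hensel's lemma, $\varphi$ has eigenlines in
$R^4$ lifting those for $ap$ and $a$, and they have a $\varphi$-stable
complement. Choose generators of the two lines, and let $y\in R$ be the matrix
entry of $\sigma$ from the second line to the first.

The element $y$ lies in the maximal ideal of $R$. If $\Pi$ is old or new at
$p$, then $\rho_\Pi(\sigma)-1$ has at most one non-zero entry, namely the value
$y_\Pi$ of $y$. Moreover $y_\Pi\ne0$ exactly when $\Pi$ is new. If $\Pi$ is old,
the eigenvalue $x_\Pi$ of $pP_p(a)$ is non-zero, by temperedness. Put
\[
 \epsilon(\Pi)=v(y_\Pi)\ \text{ if $\Pi$ is new},\qquad
 \epsilon(\Pi)=-v(x_\Pi)\ \text{ if $\Pi$ is old},
\]
and $\epsilon(\Pi)=0$ otherwise.

Let $M^\sph$ and $M^\para$ be lattices in
$\bigoplus_\Pi(\pi_p(\Pi)^\sph)^{n(\Pi)}$ and
$\bigoplus_\Pi(\pi_p(\Pi)^\para)^{n(\Pi)}$, where the sums are finite. Suppose
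that they are preserved by $\theta$, $\tau$ and $R$. They form a complex
\begin{equation}\label{eq:complex}
 0\longrightarrow M^\sph\xrightarrow{\ \theta\ }M^\para
 \xrightarrow{\ y\ }M^\para\xrightarrow{\ \tau\ }M^\sph\longrightarrow0,
\end{equation}
which is exact after inverting $\ell$, by \eqref{eq:tautheta}.

\begin{lemma}\label{lemma:length}
Suppose that $\theta$ is injective modulo $\varpi$ and that $\tau$ is
surjective. Then \eqref{eq:complex} is exact if and only if
$\sum_\Pi n(\Pi)\epsilon(\Pi)=0$.
\end{lemma}
\begin{proof}
The image of $\theta$ is saturated, so it equals $\ker y$. Put $N=\ker\tau$ and
$N'=M^\para/\theta M^\sph$. The only possible homology is the cokernel of
$y:N'\to N$. The natural injection $N\to N'$ has cokernel
$M^\sph/\tau\theta M^\sph$, of length $\sum_{\text{old}}n(\Pi)v(x_\Pi)$. The
composite $N'\to N\to N'$ is multiplication by $y$, whose cokernel has length
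$\sum_{\text{new}}n(\Pi)v(y_\Pi)$. Subtract.
\end{proof}

Fix a small $U\subset G(\A^{\infty,p})$. Put
\[
 H^\sph=H^3(\Sh_{UK},\Om(2))_\m,\qquad H=H^3(\Sh_{UK(p)},\Om(2))_\m,
\]
and let $H^\para\subset H$ be the summand where $w=-a$. By
Theorem~\ref{thm:vanishing}, these modules are free over $\Om$ and self-dual.
The maps $\theta$ and $2\tau$ are adjoint.

Let $M^\sph\subset H^\sph$ and $M^\para\subset H^\para$ be the summands on which
the eigenvalues of $\varphi$ are congruent to $ap$. By
Theorem~\ref{thm:Arthur}(1), the group ring of the Galois group over $R$ acts
through its quotient $M_4(R)$. So $H^\sph=M^\sph\otimes_RR^4$ and
$H^\para=M^\para\otimes_RR^4$, and
\begin{equation}\label{eq:monodromy}
 (\sigma-1)H^\para=yM^\para .
\end{equation}

\begin{prop}\label{prop:etale}
For these lattices the complex \eqref{eq:complex} is exact.
\end{prop}

The equality $yM^\para=\ker\tau$ is a form of the vanishing of the component
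group in \cite{vH} and \cite{Wang}. We include a proof under our hypotheses,
since it needs the same preparation as the rest.

\subsection{The special fibre}
Let $X$ and $Y$ be the geometric special fibres at $p$ of the standard integral
models of $\Sh_{UK}$ and $\Sh_{UK(p)}$. These models are quotients of moduli
schemes by a free action of a finite central group. A point of $Y$ is an abelian
surface $B$ with a polarisation $\lambda$ of degree $p^2$, and
$wB=B/\ker\lambda$.

The first model is smooth. The second is regular, and $Y$ is smooth outside the
finite set $\Sigma$ where $\ker\lambda\cong\alpha_p^2$. These points are
ordinary double points. The set $\Sigma$ is Hecke-equivariantly
$J_p(\Q)\backslash J_p(\A^\infty)/UK'$, where $K'$ is the parahoric subgroup of
the non-principal genus. For all this see \cite{Yu} and \cite[\S5]{vH}.

Nearby cycles compute the cohomology of the generic fibres, with or without
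compact supports \cite{LS}. The Picard--Lefschetz formula
\cite[Expos\'e XV]{SGA7} then gives an exact sequence
\begin{equation}\label{eq:PL}
 (\Om^\Sigma)_\m\xrightarrow{\ \beta\ }H\xrightarrow{\ \res\ }
 H^3(Y\smallsetminus\Sigma,\Om(2))_\m\longrightarrow0,
\end{equation}
and shows that $\sigma-1$ is a unit times $\beta\beta^\dagger$, where
$\beta^\dagger$ is the adjoint of $\beta$. The map $\res$ is onto because the
next term is dual to the stalks of $R^2\Psi$ on $\Sigma$, which vanish.

The tempered representations of $J_p(\Q_p)$ with a $K'$-fixed vector are those
corresponding to type IIa, and in each the fixed space is a line (\cite{RW},
\cite{DPRT}). By Theorem~\ref{thm:Arthur}(1) and (2), the rank of
$(\Om^\Sigma)_\m$ therefore equals the rank of $\sigma-1$ on $H$. So $\beta$ is
injective, and $(\sigma-1)H$ has finite index in its image.

Let $X^\flat$ and $Y^\flat$ be the complements of the supersingular loci, which
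are curves. By purity, $H^3(Y\smallsetminus\Sigma)$ injects into $H^3(Y^\flat)$,
and we regard $\res$ as taking values there. Purity also shows that
$H^3(X^\flat,\Om)_\m$ is an extension of a torsion-free module by
$H^3(X,\Om)_\m$, so it is torsion-free.

Let $\Fr$ be the Frobenius morphism. Pull-back by $\Fr$ corresponds to the
operator $F=p^2\varphi^{-1}$. Away from $\Sigma$, the kernel of Frobenius on
$\ker\lambda$ has order $p$. Dividing by it defines a morphism
$u:Y\smallsetminus\Sigma\to X$.

\begin{lemma}\label{lemma:congruence}
We have
\begin{align}
 \res\circ\,\theta&=(1-aw)\,u^*\,(1-apF^{-1}),\label{eq:cong1}\\
 \res\circ\,T&=\bigl(F+p^3F^{-1}-(p+1)w+C\bigr)\circ\res,\label{eq:cong2}
\end{align}
where $C$ is a sum of maps which factor through $H^3(X^\flat,\Om(2))_\m$.
\end{lemma}
\begin{proof}
A surface which is not supersingular has finitely many subgroup schemes of each
order. So the Hecke correspondences at $p$ are finite over $X^\flat$ and
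$Y^\flat$, where the models are smooth. Their action on the cohomology of these
loci is that of their specialised cycles, and these are determined on the dense
ordinary locus. We may pass to perfections, so that $\Fr$ is invertible.

In a lift of $\mu_p\times\Z/p$ to characteristic zero, one subgroup of order $p$
reduces to $\mu_p$ and the other $p$ reduce to $\Z/p$. For ordinary $B$, the
quotient by $\mu_p\subset\ker\lambda$ is $uB$, and the quotient by
$\Z/p\subset\ker\lambda$ is $\Fr^{-1}uwB$. Hence the trace from level $K$ to
level $K(p)$ specialises to $u^*+p\,w\,u^*F^{-1}$. Since $(1-aw)w=-a(1-aw)$,
this gives \eqref{eq:cong1}.

Next consider the $(p+1)^2$ chains $B\to A\to wB\to A'$ of isogenies of degree
$p$, with $A$ and $A'$ principally polarised. The operator $T+(p+1)^2w$ sums,
over all chains, the $p+1$ surfaces lying between $A$ and $A'$. For one chain
the first and last kernels are both multiplicative, and it contributes
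$[\Fr B]+p[wB]$. For $p^2$ chains both are \'etale, and each contributes
$[wB]+p[\Fr^{-1}B]$. For the other $2p$ chains $A\to A'$ is the Frobenius or the
Verschiebung, so the contribution depends only on $A$. It is the composite of
$B\mapsto A$ with a finite correspondence from $X^\flat$ to $Y^\flat$. Adding
these and subtracting $(p+1)^2w$ gives \eqref{eq:cong2}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:etale}}
Put $N=\ker\tau\subset M^\para$. This is the saturated sublattice of new
vectors, and on it $F=ap$ and $w=-a$. Let $h\in N$. By \eqref{eq:monodromy}, a
non-zero multiple of $h$ lies in the image of $\beta$. So $\res h$ is torsion,
and hence is killed by $C$. Now \eqref{eq:cong2} gives
\[
 \res\bigl((T-a(p+1)^2)h\bigr)=0 .
\]
The eigenvalues of $T-a(p+1)^2$ on $N$ are the numbers $-ap(p+1-ab)$, with $b$
as in \eqref{eq:IIa}. They are units, because $a$ is a simple eigenvalue of
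$\rb(\Frob_p)$. So the operator is bijective on $N$, and $\res N=0$.

Thus $N$ is contained in the part of the image of $\beta$ where $w=-a$. The two
have the same rank and $N$ is saturated, so they are equal. On the eigenspaces
$w=-a$, the map $\beta$ is therefore a split injection, and $\beta^\dagger$ is
onto. We conclude that $yM^\para=\beta\beta^\dagger H^\para=N$.

Next let $c\in M^\sph$. By \eqref{eq:PL}, we have $(1-aw)u^*c=\res h$ for some
$h$. As $\res$ commutes with $w$ and $\varphi$, we may take $h\in M^\para$. By
\eqref{eq:cong1}, the vector $\theta c-(1-apF^{-1})h$ lies in
$M^\para\cap\ker\res=N$. It is also old, since $1-apF^{-1}$ kills the new part
of $M^\para\otimes E$. So it is zero. Applying $\tau$ gives
\[
 pP_p(a)\,c=(1-apF^{-1})\,\tau h .
\]
On $M^\sph$, the element $\varphi$ acts through an element $\gamma$ of $R$. The
root of $P_p$ congruent to $a$ is $p/\gamma$, and it is simple. Hence $pP_p(a)$
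and $1-apF^{-1}$ both act as $\gamma-ap$ times a unit of $R$, and they are
injective. It follows that $c\in\tau M^\para$.

So $\tau$ maps $M^\para$ onto $M^\sph$, and hence $H^\para$ onto $H^\sph$. By
duality $\theta$ is injective modulo $\varpi$. Its image is then saturated, so
it equals $\ker y$. \qed

\section{Level lowering for the definite group}
\label{sec:definite}

We finish by proving the result used in Section~\ref{sec:main}.

\begin{thm}\label{thm:definite}
Under the hypotheses of Theorem~\ref{thm:main}, and for small
$U\subset G(\A^{\infty,\ell p})$, the map
$\theta:\cA^{U,\sph}[\m]\to\cA^{U,\para}[\m]$ is bijective.
\end{thm}
\begin{proof}
It suffices to treat the vectors fixed by a compact open subgroup
$U'_\ell\subset J_\ell(\Q_\ell)$. Let $L^\sph$ and $L^\para$ be the
corresponding spaces of $\Om$-valued functions, localised at $\m$. They are
self-dual, with $\theta$ adjoint to $2\tau$. By Theorem~\ref{thm:Ihara},
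$\theta$ is injective modulo $\varpi$, and so $\tau$ is surjective.

If $a$ is not an eigenvalue of $\rb(\Frob_p)$, then no $\Pi$ is new, by
\eqref{eq:IIa}. The two lattices then have the same rank, and $\theta$ is an
isomorphism. So assume that $a$ is a simple eigenvalue, and put
\[
 d(\Pi)=\epsilon(\Pi)\dim\Bigl(\bigotimes_{r\ne\ell,p}\pi_r(\Pi)\Bigr)^U .
\]

We first show that
\begin{equation}\label{eq:identity}
 \sum_\Pi d(\Pi)\dim\Hom_{K_\ell}\bigl(\xi,\pi_\ell(\Pi)\bigr)=0
\end{equation}
for every compact open $K_\ell\subset G(\Q_\ell)$ and every irreducible smooth
representation $\xi$ of $K_\ell$. Choose a normal open subgroup $U_\ell$ of
$K_\ell$ acting trivially on $\xi$, and a stable lattice $\xi^\circ$ in $\xi$.
As $U$ is small, $\Gamma=K_\ell/U_\ell$ acts freely on the Shimura varieties of
level $UU_\ell$ away from $p$. Their cohomology is computed by perfect complexes
over $\Om[\Gamma]$, so by Theorem~\ref{thm:vanishing} its localisation is
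projective. The exact complex of Proposition~\ref{prop:etale} thus consists of
projective $\Om[\Gamma]$-modules, and it splits. It remains exact after applying
$\Hom_\Gamma(\xi^\circ,-)$, and Lemma~\ref{lemma:length} gives
\eqref{eq:identity}.

Now let $h'$ be the idempotent of $U'_\ell$, and let $h$ be a transfer of $h'$.
The elements which lie in a compact subgroup form an open and closed set,
preserved by stable conjugacy and by transfer. So we may assume that $h$ is
supported on that set. Then $h$ is a finite sum of functions, each supported on
a compact open subgroup. Averaging each under conjugation by that subgroup does
not change its traces. Hence $\Pi\mapsto\tr\pi_\ell(\Pi)(h)$ is a finite linear
combination of the multiplicities in \eqref{eq:identity}. By
Theorem~\ref{thm:Arthur}(3),
\[
 \sum_\Pi d(\Pi)\dim\pi'_\ell(\Pi)^{U'_\ell}=0 .
\]

By Theorem~\ref{thm:Arthur}(2) and Lemma~\ref{lemma:length}, the complex
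\eqref{eq:complex} for $L^\sph$ and $L^\para$ is exact. It consists of free
$\Om$-modules, so it stays exact after tensoring with $k$. A vector in
$L^\para\otimes k$ killed by $\m$ is killed by $y$, and hence equals
$\theta g$ for some $g$. Since $\theta$ is injective, $g$ is also killed by
$\m$.
\end{proof}

\begin{remark}
The hypothesis on Frobenius enters twice. It makes the ramification at $p$
depend on a single element $y$, and it makes $T-a(p+1)^2$ invertible on the new
vectors. For elliptic curves the analogous hypothesis is removed by Ribet's
argument with an auxiliary prime. A full Mestre--Oesterl\'e theorem for abelian
surfaces would need a substitute for that argument, together with the case
$\ell=p$.
\end{remark}

\end{document}
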